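# Courant's nodal domain theorem and unimodality of the ground state fail for the fractional Laplacian on convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $s\in(0,1)$, the second Dirichlet eigenfunction of $(-\Delta)^s$ on a smooth convex domain can have at least three nodal domains in the plane, and arbitrarily many in each dimension $d\ge3$. Moreover, the ground state of a long ellipsoid has non-convex superlevel sets when $d\ge3$, or when $d=2$ and $s\ge1/2$. Both results come from splitting an eigenfunction into a core and a small algebraic tail, as Coulon and Roquejoffre did for the fractional heat kernel.

## 1. Introduction

Let $0<s<1$, $\alpha=2s$, $q=d+\alpha$ and $\kappa(z)=c_{d,s}|z|^{-q}$. Put
$$\mathcal E(u,v)=\int|\zeta|^\alpha\hat u\,\overline{\hat v}\,d\zeta=\frac12\iint(u(z)-u(z'))(v(z)-v(z'))\kappa(z-z')\,dz\,dz'.$$
The Dirichlet fractional Laplacian on a bounded Lipschitz domain $\Omega$ is the operator of this form on
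$$H(\Omega)=\{u\in H^s(\mathbb R^d):u=0\text{ a.e. off }\Omega\}.$$
Its eigenvalues are $\lambda_1<\lambda_2\le\cdots$. A *nodal domain* of an eigenfunction $u$ is a component of $\{z\in\Omega:u(z)\ne0\}$.

### Nodal domains

Courant's theorem says that the $n$-th eigenfunction of $-\Delta$ has at most $n$ nodal domains. Its fractional analogue on connected domains has been open even for $n=2$; see the introduction of [4]. The following was known.

- Courant-type bounds hold for the *extension* of an eigenfunction to one more dimension [2, 14]. For $d\ge2$ they do not bound the number of nodal domains of the eigenfunction itself.
- In a ball, second eigenfunctions have two nodal domains [4, 12, 13].
- After adding a *potential*, the second eigenfunction on an interval can change sign twice (Andrews and Chen [1]).

We disprove the fractional Courant theorem without a potential and on convex domains. For $d\ge3$, no bound depending only on $n,d,s$ holds even in this class.

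**Theorem 1.** *Let $s\in(0,1)$ and $N\in\mathbb N$. In each case below there is a bounded domain $\Omega\subset\mathbb R^d$ with $\lambda_2$ simple and with the stated properties.*

1. *$d\ge3$: $\Omega$ is convex and the second eigenfunction has at least $N$ nodal domains.*
2. *$d=2$: $\Omega$ is convex and the second eigenfunction has at least three nodal domains.*
3. *$d=2$: $\Omega$ is star-shaped and the second eigenfunction has at least $N$ nodal domains.*

*In cases 1 and 2, $\Omega$ can be chosen smooth and strictly convex, or a polytope.*

### The ground state

The ground state of $-\Delta$ on a convex domain is log-concave [6]. The fractional question was raised in [3]. Dyda and Kulczycki [11] asked whether the ground state is "log-concave or at least unimodal". On doubly symmetric planar convex domains it is unimodal on lines parallel to the axes; see [11]. Unimodality on all lines is equivalent to convexity of all superlevel sets.

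De Nitti, Fernández-Real, Grube and Prasad [10] recently showed that log-concavity fails on long ellipsoids. Their argument, a polynomial lower bound on the tail, is compatible with unimodality. We show that this weaker property also fails, and by an arbitrarily large factor.

**Theorem 2.** *Let $d\ge3$ and $0<s<1$, or let $d=2$ and $1/2\le s<1$. Let $\varepsilon>0$. For all large $L$, the positive ground state $u$ of*
$$\{(x,y)\in\mathbb R\times\mathbb R^{d-1}:x^2/L^2+|y|^2<1\}$$
*satisfies $u(P_1)\le\varepsilon\min\{u(P_0),u(P_2)\}$ for some interior points $P_0,P_2$ and some $P_1$ on the segment joining them.*

I do not settle whether the nodal count is unbounded on convex *planar* domains, or whether planar ground states are unimodal for small $s$.

### Method

Coulon and Roquejoffre [9] showed that, for $s$ near $1$, the fractional heat kernel is approximately a Gaussian plus an algebraic tail of size $1-s$. Fisher–KPP propagation changes character where the two terms cross.

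We use this idea at fixed $s$, with the thinness of the domain as the small parameter. For Theorem 1, the tail has its own nodal set, which we place across the boundary. For Theorem 2, we locate the crossover from Gaussian to algebraic decay, where a level set bends the wrong way.

The planar version of the core limit (Lemma 4) is essentially due to Chen [8], and its scales appear in [11]. We prove the version we need. Obtaining positivity up to the boundary from a distant source, as in Lemma 6, is in the spirit of [7].

## 2. Preliminaries

We use these standard facts. Eigenfunctions are continuous in $\Omega$. The ground state is positive and unique up to a factor, so it is fixed by any Steiner symmetrization that fixes $\Omega$. The Dirichlet heat kernel increases with the domain and lies below the free one. Hence an eigenfunction satisfies $\|u\|_\infty\le Ce^{\lambda}\|u\|_2$. A ground state also satisfies $e^{-t(-\Delta)^s}u\ge e^{-\lambda t}u$, and letting $t\downarrow0$ gives
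$$\mathcal E(u,w)\le\lambda\int uw\qquad\text{for all }0\le w\in H^s(\mathbb R^d).\tag{1}$$

Write $z=(x,y)\in\mathbb R^k\times\mathbb R^m$ and $\zeta=(\xi,\eta)$, where $k\in\{1,2\}$ and $m=d-k\ge1$. Let $B_h\subset\mathbb R^m$ be the centred ball of radius $h$. Let $\mu<\mu_2$ be the first two eigenvalues of $B_1$, and let $\psi$ be its $L^2$-normalized ground state. Then $\psi_h=h^{-m/2}\psi(\cdot/h)$ is the ground state of $B_h$, with eigenvalue $\mu h^{-\alpha}$.

The function $\psi$ is radially nonincreasing and lies in $C^s(\mathbb R^m)$ [15]. Therefore, for $h,h'\in[\frac12,1]$,
$$\|\psi_h-\psi_{h'}\|_2^2\le\|\psi_h-\psi_{h'}\|_1\|\psi_h-\psi_{h'}\|_\infty\le C|h-h'|^{1+s}.\tag{2}$$

Set $\sigma=\min\{2,m+\alpha\}>1$. For $\rho\ge3$ define
$$\gamma(\rho)=\rho^{-\sigma}\quad(m+\alpha\ne2),\qquad\gamma(\rho)=\rho^{-2}\log\rho\quad(m+\alpha=2).$$

**Lemma 3.** *Let $\chi_0\in C_c^\infty(\mathbb R^k)$, $\chi(x)=\chi_0((x-x_*)/\rho)$, $h\in[\frac12,1]$ and $w=\chi(x)\psi_h(y)$. There is a function $R$ with $|R|\le C(\chi_0)\gamma(\rho)$, equal to $\kappa*w$ where $x\notin\operatorname{supp}\chi$, such that*
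$$\mathcal E(v,w)=\mu h^{-\alpha}\int vw-\int vR\tag{3}$$
*whenever $v\in H^s(\mathbb R^d)$ and $\chi v=0$ for $|y|\ge h$. If we assume instead that $v,\chi\ge0$, then (3) holds with "$\le$".*

*Proof.* Put
$$R(x,y)=\frac12\iint\big[\chi(x+t)+\chi(x-t)-2\chi(x)\big]\psi_h(y+t')\,\kappa(t,t')\,dt\,dt'.$$
Integrating first in $t'$ gives
$$|R|\le C\int\min\{|t|^2\rho^{-2},1\}\min\{|t|^{-k-\alpha},|t|^{-q}\}\,dt\le C\gamma(\rho).$$
Also $\hat R=-(|\zeta|^\alpha-|\eta|^\alpha)\hat w$. The remaining part of $\mathcal E(v,w)$, with symbol $|\eta|^\alpha$, is
$$\int\mathcal E_{\mathbb R^m}\big(\chi(x)v(x,\cdot),\psi_h\big)\,dx.$$
Apply the equation for $\psi_h$ in the first case, and (1) for $\psi_h$ in the second. ∎

## 3. The core

Let $\rho=\rho_n\to\infty$ and $\gamma=\gamma(\rho)$. Consider domains $\Omega_n\subset\{(\rho x,y):|y|<h_n(x)\}$ with $0\le h_n\le1$, and put
$$V_n=\gamma^{-1}\mu(h_n^{-\alpha}-1)\in[0,\infty].$$
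We work in one of two settings.

- **(a)** $D$ is the unit ball of $\mathbb R^k$, $V\ge0$ is smooth on $\mathbb R^k$, and $V_n\to\infty$ uniformly on $\{|x|\ge1+\delta\}$ for each $\delta>0$.
- **(b)** $D=\mathbb R$, $\sigma=2$, and $V_n\ge V=s\mu x^2$.

In both settings assume that $V_n\to V$ in $C^1_{\rm loc}(D)$. Assume also that, for each compact $K\subset D$ and all large $n$,
$$\Omega_n\supset\{(\rho x,y):x\in K,\ |y|<h_n(x)-\gamma^2\}.\tag{4}$$

**Lemma 4.** *There is $a=a(m,s)>0$ with the following property. Let $\nu_j$ be the Dirichlet eigenvalues on $D$ of*
$$F(f)=a\int|\xi|^\sigma|\hat f|^2+\int Vf^2.$$
*Then $(\lambda_j(\Omega_n)-\mu)/\gamma\to\nu_j$. If $\nu_j$ is simple, with normalized eigenfunction $f$, then suitably normalized $j$-th eigenfunctions satisfy $u_n(\rho x,y)\to f(x)\psi(y)$ in $L^2(\mathbb R^d)$.*

*Proof.* For $u\in H(\Omega_n)$ put $U(x,y)=u(\rho x,y)$, and let $\tilde U$ be its Fourier transform in $x$. Then
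$$F_n(U):=\frac{\mathcal E(u,u)-\mu\|u\|_2^2}{\gamma\rho^k}=T_n(U)+K_n(U),$$
where
$$T_n(U)=\gamma^{-1}\int(|\eta|^\alpha-\mu)|\hat U|^2,\qquad K_n(U)=\int Q_{n,|\xi|}(\tilde U(\xi,\cdot))\,d\xi,$$
$$Q_{n,r}(v)=\int\gamma^{-1}\big[(r^2\rho^{-2}+|\eta|^2)^s-|\eta|^\alpha\big]|\hat v(\eta)|^2\,d\eta.$$

*Step 1: the multiplier.* For $v\in L^2(B_1)$, the function $\hat v$ is continuous and $\|\hat v\|_\infty\le C\|v\|_2$. We claim that
$$Q_{n,r}(v)\to r^\sigma Q(v),\qquad0\le Q_{n,r}(v)\le C(1+r^2)\|v\|_2^2,\tag{5}$$
for a form $Q$ with $a:=Q(\psi)>0$.

If $m+\alpha>2$, the multiplier is bounded by, and converges to, the locally integrable function $sr^2|\eta|^{\alpha-2}$. This gives $Q(v)=s\int|\eta|^{\alpha-2}|\hat v|^2$.

Otherwise $m=1$ and $\alpha\le1$. The multiplier then tends to zero uniformly away from $\eta=0$. The substitution $\eta=rt/\rho$ shows that its integral over $[-1,1]$ tends to $cr^\sigma$. Here $c=\int_{\mathbb R}((1+t^2)^s-|t|^\alpha)\,dt$ if $\alpha<1$, and $c=1$ if $\alpha=1$. This gives $Q(v)=c|\hat v(0)|^2$.

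These computations also give the bound in (5) for $r=1$. The general bound follows because the multiplier is increasing and concave in $r^2$.

*Step 2: compactness and lower bound.* Suppose that $\|U_n\|_2=1$ and $F_n(U_n)\le C$. Put $f_n(x)=\int U_n(x,y)\psi(y)\,dy$. Slice by slice,
$$T_n(U_n)\ge\int V_nU_n^2,\qquad T_n(U_n)\ge\gamma^{-1}(\mu_2-\mu)\|U_n-f_n\psi\|_2^2.$$
So $U_n-f_n\psi\to0$ in $L^2$, and the measures $f_n^2\,dx$ are tight. For fixed $r$, monotonicity in $r$ and (5) give
$$C\ge\int_{|\xi|>r}Q_{n,r}(\tilde U_n(\xi,\cdot))\,d\xi=ar^\sigma\int_{|\xi|>r}|\hat f_n|^2+o(1).$$
By the Kolmogorov–Riesz criterion, a subsequence of $U_n$ converges in $L^2$ to some $f\psi$, and $f=0$ off $D$. Pass to a further subsequence whose slices converge for a.e. $x$ and for a.e. $\xi$. Fatou's lemma and (5) give $F(f)\le\liminf F_n(U_n)$.

*Step 3: upper bound.* For $f\in C_c^\infty(D)$ set $U_n=f(x)\psi_{h_n(x)-\gamma^2}(y)$. The map $f\mapsto U_n$ is a linear isometry, the support of $U_n$ is admissible by (4), and $T_n(U_n)\to\int Vf^2$.

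Let $e_n=U_n-f\psi$. Since $h_n-1=O(\gamma)$ in $C^1_{\rm loc}(D)$, estimate (2) gives
$$\|e_n(x,\cdot)-e_n(x',\cdot)\|_2^2\le C\gamma^{1+s}\min\{|x-x'|^{1+s},1\}.$$
The $e_n$ have a common compact support, $t\mapsto t^s$ is subadditive, and $1+s>\alpha$. Hence
$$K_n(e_n)\le\gamma^{-1}\int|\xi|^\alpha|\hat e_n|^2\le C\gamma^s\to0.$$
By (5) and dominated convergence, $K_n(f\psi)\to a\int|\xi|^\sigma|\hat f|^2$. Thus $F_n(U_n)\to F(f)$.

*Step 4: conclusion.* Step 3 and min–max give $\limsup(\lambda_j-\mu)/\gamma\le\nu_j$. By Step 2, the first $j$ normalized eigenfunctions converge along a subsequence to $f^1\psi,\dots,f^j\psi$, with the $f^i$ orthonormal. Applying Step 2 to their linear combinations gives the matching lower bound.

Finally, $F(f^i)\le\nu_i$ for each $i\le j$. By induction, $f^i$ is an eigenfunction for $\nu_i$. If $\nu_j$ is simple, the limit $f^j$ is therefore unique up to sign. ∎

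## 4. Proof of Theorem 1

Take $k=1$ if $d=2$, and $k=2$ if $d\ge3$. Let $D$ be the unit ball of $\mathbb R^k$. Given $f\in L^2(D)$, define its tail
$$S(x)=\int_D\frac{f(x')}{|x-x'|^q}\,dx',\qquad|x|>1.$$

### 4.1. Designing the tail

**Lemma 5.** *Let $N=2$ if $k=1$, and let $N$ be arbitrary if $k=2$. There is a smooth convex $V\ge0$ on $\mathbb R^k$ such that $\nu_2$ is simple and the tail $S$ of its eigenfunction $f$ has the following property.*

*There are a bounded open convex set $G\supset\overline D$, a compact set $\Sigma\subset\overline G\setminus\overline D$ on which $S<0$, and points $b_1,\dots,b_N\in G\setminus\overline D$ at which $S>0$. The points $b_i$ lie in different components of $G\setminus\Sigma$.*

*Proof. Step 1: a small nonzero mean.* Let $A_0$ be the operator of $F$ with $V=0$, and let $\nu$ be its second eigenvalue. The corresponding eigenspace has an orthonormal basis
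$$\phi_i=x_i\,\phi(|x|),\qquad i\le k,$$
with $\phi>0$ on $(0,1)$. This is classical for $\sigma=2$ and is proved in [12] for $\sigma<2$; see also [4].

These eigenfunctions are odd under $x\mapsto-x$. Hence $(A_0-\nu)g=1$ has an even solution $g\ne0$. The function $\phi_1g$ is odd and nonzero, so there is an odd $P\in C_c^\infty(D)$ with $\int P\phi_1g<0$. Set
$$W=P+\Lambda\Big(1+\sum_{i\le k}i\,x_i^2\Big),$$
with $\Lambda$ so large that $W$ is positive and convex.

When $k=2$, the odd function $P$ does not contribute to the matrix $(\int W\phi_i\phi_j)$. This matrix is diagonal, and its first entry is strictly the smaller. For both values of $k$, first-order perturbation theory now shows that the second eigenvalue $\nu(t)=\nu+O(t)$ of $A_0+tW$ is simple for small $t>0$. Its normalized eigenfunction $f_t$ can be chosen to converge to $\phi_1$ in $L^2$.

Testing its equation with $g$ and using parity,
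$$M:=\int f_t=\int(\nu(t)-\nu-tW)f_tg=-t\int P\phi_1g+o(t).$$
Thus $M>0$ and $M\to0$, whereas $p:=\int xf_t$ tends to a nonzero vector.

*Step 2: the nodal set of the tail.* Rotate so that $p=|p|e$, where $e$ is the first basis vector. Put $r=q|p|/(2M)$, so that $r\to\infty$. Taylor's formula for $|X-x'/r|^{-q}$ gives
$$\frac{|rX|^qS(rX)}M=1+\frac{2X\cdot e}{|X|^2}+O\Big(\frac1{Mr^2}\Big)=\frac{|X+e|^2-1}{|X|^2}+o(1)\tag{6}$$
in $C^2_{\rm loc}(\mathbb R^k\setminus\{0\})$ as $t\to0$. Fix a small $t$ and take $V=tW$, $f=f_t$.

*Step 3: the set $G$.* If $k=1$, take $G=(-4r,2r)$, $\Sigma=\{-r\}$, $b_1=-3r$ and $b_2=r$.

Let $k=2$. By (6) and the implicit function theorem, $\{S=0\}$ contains an arc near $-2re$ on which $\nabla S\ne0$. After scaling by $1/r$, this arc is $C^2$-close to an arc of the circle $|X+e|=1$. In particular it is strictly convex, and $\nabla S$ points outwards.

Choose distinct points $Z_1,\dots,Z_N$ on the arc. Let $G_0$ be the convex hull of these points and the square $[-2,2]^2$. The square and the other points $Z_j$ lie strictly on the inner side of the tangent at $Z_i$. Therefore
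$$\nabla S(Z_i)\cdot(x-Z_i)\le-c|x-Z_i|\qquad(x\in G_0).$$
It follows that there are small disjoint discs $\Delta_i$ centred at $Z_i$ with $S<0$ on $G_0\cap\partial\Delta_i$.

Let $G$ be an open convex neighbourhood of $G_0$ so small that $S<0$ on $\Sigma=\overline G\cap\bigcup_i\partial\Delta_i$. Since $Z_i\in G$ and $\nabla S(Z_i)\ne0$, each $G\cap\Delta_i$ contains a point $b_i$ with $S(b_i)>0$. ∎

### 4.2. The eigenfunction has the sign of the tail

Fix $V,f,G$ from Lemma 5. Fix $\beta>0$ with $\beta\sup_G|x|\le1/4$. With $\gamma=\gamma(L)$, define
$$h_L(x)=1-\beta(|x|-1)_+-\frac{\gamma V(x)}{\alpha\mu}\quad\text{on }G,\qquad h_L=0\quad\text{off }G.$$
For large $L$, the function $h_L$ is concave and at least $1/2$ on $G$. So
$$\Omega_L^+=\{(Lx,y):x\in G,\ |y|<h_L(x)\}$$
is convex.

Let $\Omega_L\subset\Omega_L^+$ be any Lipschitz domains satisfying (4) with $\rho=L$. Lemma 4 applies in setting (a). Thus $\lambda=\lambda_2(\Omega_L)$ is simple for large $L$, and $\lambda\to\mu$. Its eigenfunction $u$ can be normalized so that $u(Lx,y)\to f(x)\psi(y)$ in $L^2$, and hence in $L^1$.

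**Lemma 6.** *Let $Y\subset\overline G\setminus\overline D$ be compact, with $S\ne0$ on $Y$. For large $L$, we have $u(Lx,y)S(x)>0$ at every point $(Lx,y)\in\Omega_L$ with $x\in Y$.*

*Proof.* Constants here are independent of $L$. Put
$$\Omega^\delta=\{(Lx,y)\in\Omega_L:|x|>1+\delta\},\qquad[u]_\delta=\sup_{\Omega^\delta}|u|.$$

*Step 1: a comparison estimate.* Fix $0<\delta<\delta'<1$, an open set $X\subset\{|x|>1+\delta'\}$ and a compact set $X'\subset X$. Let $O=\{(Lx,y)\in\Omega_L:x\in X\}$.

With $h=1-\beta\delta/2$, we have $\psi_h\ge c$ on $\Omega^\delta$, and $\mu h^{-\alpha}-\lambda\ge c$ for large $L$. Consequently $\mathcal L=(-\Delta)^s-\lambda$ obeys the weak maximum principle in $O$. Indeed, suppose that $v\in H^s$, $v\ge0$ off $O$, and $\mathcal Lv\ge0$ weakly in $O$. Testing with $v^-$ gives
$$\mu h^{-\alpha}\|v^-\|_2^2\le\mathcal E(v^-,v^-)\le\lambda\|v^-\|_2^2,$$
so $v^-=0$.

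Take a smooth cutoff $0\le\vartheta\le1$, equal to $1$ for $|x|\le1+\delta$ and to $0$ for $|x|\ge1+(\delta+\delta')/2$. Write $u^{\rm in}=\vartheta(\cdot/L)u$ and $u^{\rm out}=u-u^{\rm in}$. Then $\mathcal Lu^{\rm out}=J:=\kappa*u^{\rm in}$ in $O$. The $L^1$ convergence gives
$$L^{m+\alpha}J(Lx,y)\to c_{d,s}\|\psi\|_1\,S(x)\tag{7}$$
uniformly for $x\in G$, $|x|\ge1+\delta'$ and $|y|\le1$.

Choose nonnegative $\chi_0,\chi_1\in C_c^\infty(\mathbb R^k)$ with $\chi_0=0$ on $X'$, $\chi_0=1$ on $\overline G\setminus X$, and $\chi_1=1$ on $G$. Put $w_i=\chi_i(\cdot/L)\psi_h$. Then $w_0\ge c$ on $\Omega^\delta\setminus O$. By Lemma 3,
$$\mathcal Lw_0\ge-C\gamma,\qquad\mathcal Lw_1\ge c\qquad\text{in }O.$$
Let $J_0=\inf_OJ$. For suitable constants, the function
$$v=u^{\rm out}+C_1[u]_\delta\,w_0+C_2\big(C_3\gamma[u]_\delta-J_0\big)_+w_1$$
is therefore nonnegative off $O$ and satisfies $\mathcal Lv\ge0$ in $O$. So $v\ge0$, and
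$$u(Lx,y)\ge-C\big(C_3\gamma[u]_\delta-J_0\big)_+\qquad(x\in X').\tag{8}$$

If $J_0>C_3\gamma[u]_\delta$, then $\mathcal Lv$ is bounded below in $O$ by a positive constant. The comparison then also applies to $v-\epsilon\varphi$, for any $\varphi\in C_c^\infty(O)$ and small $\epsilon>0$. In this case $u>0$ at all points $(Lx,y)\in\Omega_L$ with $x\in X'$.

*Step 2: iteration.* Let $\delta''>\delta'$. Apply (8) to $\pm u$, with $X=\{|x|>1+\delta'\}$ and $X'=\overline G\cap\{|x|\ge1+\delta''\}$. Together with (7), this gives
$$[u]_{\delta''}\le C\big(\gamma[u]_\delta+L^{-m-\alpha}\big).$$
We have $\|u\|_\infty\le CL^{k/2}$ and $\gamma\le1/L$. Iterating $d+2$ times along an increasing chain of parameters gives
$$[u]_\delta\le C_\delta L^{-m-\alpha}\qquad\text{for every }\delta>0.$$

*Step 3: the sign.* Splitting $Y$ and changing signs if necessary, assume that $S>0$ on $Y$. Take $X'=Y$, a small neighbourhood $X$ of $Y$ on which $S\ge c$, and small $\delta,\delta'$. By (7), $J_0\ge cL^{-m-\alpha}$. By Step 2, $\gamma[u]_\delta=o(L^{-m-\alpha})$. The last assertion of Step 1 completes the proof. ∎

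### 4.3. Conclusion

Choose a smooth strictly convex domain, or a polytope, $\Omega_L$ with
$$(1-\gamma^3)\Omega_L^+\subset\Omega_L\subset\Omega_L^+.$$
It satisfies (4), because the functions $h_L$ are uniformly Lipschitz on $G$.

By Lemma 6, for large $L$ we have $u(Lb_i,0)>0$, while $u<0$ on the whole part of $\Omega_L$ lying over $L\Sigma$. Every path in $\Omega_L$ joining two of the points $(Lb_i,0)$ meets that part. Thus $u$ has at least $N$ positive nodal domains and at least one negative one. This proves cases 1 and 2.

For case 3, recall that $G=(-4r,2r)$. Take $N-1$ narrow closed sectors with vertex at the origin, otherwise disjoint, which leave $\Omega_L^+$ through the interior of its left end. Obtain $\Omega_L$ from $\Omega_L^+$ by removing their intersections with $\{x\le-rL/2\}$.

The domain $\Omega_L$ is Lipschitz and star-shaped, satisfies (4), and has $N$ prongs. By Lemma 6, in each prong $u<0$ on the section $x=-rL$ and $u>0$ on the section $x=-3rL$. So each prong contains its own positive nodal domain. ∎

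## 5. Proof of Theorem 2

Now $k=1$ and $m=d-1$. The hypothesis says exactly that $q\ge3$, so $\sigma=2$. Let $\Omega$ be the ellipsoid, $\lambda=\lambda_1(\Omega)$ and $h(x)=(1-x^2/L^2)_+^{1/2}$. For $x>0$ define
$$A(\pm x)=\int u(x,y)\,dy,\qquad\mathcal M(x)=\int_0^xA,\qquad\tau(x)=L^2x^{-q-2}\mathcal M(x).$$
The function $\tau$ will be the size of the algebraic tail.

By Steiner symmetry, $u$ is even in $x$ and $A$ is nonincreasing on $(0,\infty)$. The function $A$ is also continuous. Thus $xA(x)\le\mathcal M(x)$, and $\tau(x')\asymp\tau(x)$ for $x/8\le x'\le8x$.

We will choose $\delta$ small, then $K$ large, and finally $L$ large. Constants without the subscript $\delta$ depend only on $d$ and $s$.

**Step 1: the Gaussian core.** Define $\ell$ by $\gamma(\ell)=\ell^2/L^2$, so that $\ell=L^{1/2+o(1)}$. Lemma 4 applies in setting (b) with $\rho=\ell$, and the limit is a harmonic oscillator. Hence
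$$0\le\lambda-\mu\le C\ell^2/L^2.$$
After normalization, $A(\ell\,\cdot)$ converges to a Gaussian in $L^2$. By monotonicity it also converges pointwise on $(0,\infty)$.

For $K$ large and $K\ell/4\le x\le3L^{3/4}$, it follows that
$$\mu h(x)^{-\alpha}-\lambda\asymp x^2/L^2,\qquad x^{1-q}\le\gamma(x)\le16K^{-2}x^2/L^2.\tag{9}$$

Consider the ratio
$$\Phi(x)=\frac{A(x)}{\tau(x)}=\frac{xA(x)}{\mathcal M(x)}\cdot\frac{x^{q+1}}{L^2}\le L^q\qquad(0<x<L).$$
At $x=K\ell$ the first factor has a positive limit. The second is at least $\ell^{q-1}\gamma(\ell)$, which equals $\ell^{q-3}$ if $q>3$ and $\log\ell$ if $q=3$. Therefore
$$\Phi(K\ell)\to\infty\quad\text{as }L\to\infty,\text{ for each fixed }K.\tag{10}$$

**Step 2: the transverse profile.** For $0<x\le3L^{3/4}$ and large $L$, we claim that
$$\begin{aligned}u(x,y)&\le C(1-|y|)^sA(x)&&(|y|<1),\\u(x,y)&\ge c_\delta A(x)&&(|y|\le1-\delta).\end{aligned}\tag{11}$$

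Let $I(x)=\int u(z')(1+|z'-(x,0)|)^{-q}\,dz'$. The Dirichlet heat kernel of a half-space $\Pi$ satisfies [5]
$$p_1^\Pi(z,z')\le C\operatorname{dist}(z,\Pi^c)^s(1+|z-z'|)^{-q}.$$
Comparing $\Omega$ with the half-spaces tangent to $\{|y|<1\}$ gives $u(x,y)\le C(1-|y|)^sI(x)$ throughout $\Omega$.

Conversely, let $z=(x,y)$ with $|y|\le1-\delta$, and let $r\le\delta/2$. For large $L$ the ball $B_r(z)\subset\mathbb R^d$ lies in $\Omega$. Since $(-\Delta)^su\ge0$ there, the Poisson formula for the ball gives
$$u(z)\ge c\int_{|z'-z|>r}\frac{r^\alpha u(z')\,dz'}{(|z'-z|^2-r^2)^s|z'-z|^d}\ge cr^\alpha\Big(I(x)-\int_{B_r(z)}u\Big).$$
By the upper bound, the last integral is at most $Cr^dI(x)$. Taking $r$ small gives $u(z)\ge c_\delta I(x)$. The upper bound and the case $\delta=1/2$ show that $A\asymp I$, and (11) follows.

**Step 3: the tail is a lower bound.** We claim that
$$A(2x)\ge c\,\tau(x)\qquad(K\ell\le x\le L^{3/4}).\tag{12}$$

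Fix a nonzero $\chi_0\in C_c^\infty((\frac12,1))$ with $\chi_0\ge0$. Let
$$w(t,y)=\chi_0\big((t-2x)/x\big)\,\psi_{h(3x)}(y).$$
Then $w\in H(\Omega)$, so $\mathcal E(u,w)=\lambda\int uw$. The inequality in Lemma 3 gives
$$\big(\mu h(3x)^{-\alpha}-\lambda\big)\int uw\ge\int uR.$$
By (9), the left side is at most $Cx^3L^{-2}A(2x)$.

On $\Omega$ we have $R\ge cx^{1-q}$ for $0\le t\le x$, and $R\ge-C\gamma(x)$ for $2x\le t\le3x$. Elsewhere $R\ge0$. So the right side is at least
$$cx^{1-q}\mathcal M(x)-Cx\gamma(x)A(2x).$$
Absorbing the last term by means of (9) proves (12).

**Step 4: above the tail, the decay is fast.** Let $K\ell/4\le x\le L^{3/4}$, $0<\delta\le1$ and $\rho=\delta x$. Let
$$w(t,y)=\chi_0\big((t-x)/\rho\big)\,\psi_{h(x)}(y).$$
Identity (3) holds with $v=u$. Together with (1), it gives
$$\big(\mu h(x)^{-\alpha}-\lambda\big)\int uw\le\int uR.$$
By (9) and (11), the left side is at least $cx^2L^{-2}\rho A(x+\rho)$. Lemma 3 gives
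$$R(t,y)\le C\begin{cases}\rho(x+|t|)^{-q},&t\le x/2,\\\rho^{1-q},&x/2<t\le x,\\\gamma(\rho),&x<t\le x+2\rho,\\\rho(t-x)^{-q},&t>x+2\rho.\end{cases}$$
Using the monotonicity of $A$ and $\rho^{1-q}\le\gamma(\rho)$, we obtain
$$\int uR\le C\rho\big[x^{-q}\mathcal M(x)+\rho^{-q}xA(x/2)+\gamma(\rho)A(x)\big].$$
Since $\gamma(\rho)\le\delta^{-2}\gamma(x)$, estimate (9) yields
$$A((1+\delta)x)\le\frac{C}{\delta^2K^2}A(x)+C\tau(x)\Big(1+\delta^{-q}\frac{xA(x/2)}{\mathcal M(x)}\Big).\tag{13}$$

Now let $x\ge K\ell$. Apply (13) at $x/4$ with $\delta=1$, where the last bracket is at most $3$. Using (9) again,
$$xA(x/2)\le CK^{-2}xA(x/4)+Cx\tau(x)\le CK^{-2}\mathcal M(x).$$
If $K^2\ge\delta^{-q}$, the bracket in (13) is therefore bounded independently of $\delta$. We conclude that
$$\Phi((1+\delta)x)\le\omega\,\Phi(x)+C_*,\qquad\omega=\frac{C_*}{\delta^2K^2},\qquad K\ell\le x\le L^{3/4},\tag{14}$$
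with $C_*=C_*(d,s)$.

**Step 5: the crossover.** Given $\delta\in(0,1/2)$, choose
$$\Lambda>\max\{1+2C_*,\,1/c_\delta\}.$$
Then choose $K$ large enough for the previous steps and for $\omega\le\min\{2^{-5q},1/\Lambda\}$.

Iterate (14) $n=\lceil\frac15\log_2L\rceil$ times, starting from $K\ell$. All points visited are at most $2^nK\ell=L^{7/10+o(1)}$, so they lie in the permitted range. At the last point,
$$\Phi\le\omega^nL^q+2C_*<\Lambda.$$
By (10) and continuity, for large $L$ there is $x_0\in[K\ell,L^{3/4}]$ with $\Phi(x_0)=\Lambda$. Write $\tau_0=\tau(x_0)$. By (14) and (12),
$$A(x_0)=\Lambda\tau_0,\qquad A((1+\delta)x_0)\le C\tau_0,\qquad A(2x_0)\ge c\tau_0.$$

Let $e\in\mathbb R^{d-1}$ be a unit vector, and set
$$P_0=(x_0,(1-\delta)e),\qquad P_2=(2x_0,0),$$
$$P_1=(1-\delta)P_0+\delta P_2=\big((1+\delta)x_0,(1-\delta)^2e\big).$$
These points lie in $\Omega$ for large $L$. By (11),
$$u(P_0)\ge c_\delta\Lambda\tau_0\ge\tau_0,\qquad u(P_2)\ge c\tau_0,\qquad u(P_1)\le C\delta^s\tau_0.$$
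The constants $c,C$ do not depend on $\delta$. Choosing $\delta$ small in terms of $\varepsilon$ proves Theorem 2. ∎

## References

1. B. Andrews, S. Chen, *Counterexample to the second eigenfunction having one zero for a non-local Schrödinger operator*, arXiv:2507.19016.
2. R. Bañuelos, T. Kulczycki, *The Cauchy process and the Steklov problem*, J. Funct. Anal. 211 (2004).
3. R. Bañuelos, T. Kulczycki, P. J. Méndez-Hernández, *On the shape of the ground state eigenfunction for stable processes*, Potential Anal. 24 (2006).
4. J. Benedikt, V. Bobkov, R. N. Dhara, P. Girg, *Nonradiality of second eigenfunctions of the fractional Laplacian in a ball*, Proc. Amer. Math. Soc. 150 (2022); arXiv:2102.08298.
5. K. Bogdan, T. Grzywny, *Heat kernel of fractional Laplacian in cones*, Colloq. Math. 118 (2010).
6. H. J. Brascamp, E. H. Lieb, *On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems*, J. Funct. Anal. 22 (1976).
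7. L. Caffarelli, X. Ros-Oton, J. Serra, *Obstacle problems for integro-differential operators: regularity of solutions and free boundaries*, Invent. Math. 208 (2017).
8. R. Chen, *Fundamental gaps of the restricted fractional Laplacian on thin planar convex domains*, arXiv:2611.30610.
9. A.-C. Coulon, J.-M. Roquejoffre, *Transition between linear and exponential propagation in Fisher-KPP type reaction-diffusion equations*, Comm. Partial Differential Equations 37 (2012).
10. N. De Nitti, X. Fernández-Real, F. Grube, H. Prasad, *Superharmonicity of the fractional ground state*, arXiv:2608.11686.
11. B. Dyda, T. Kulczycki, *Spectral gap for stable process on convex planar double symmetric domains*, Potential Anal. 27 (2007); arXiv:math/0610283.
12. B. Dyda, A. Kuznetsov, M. Kwaśnicki, *Eigenvalues of the fractional Laplace operator in the unit ball*, J. London Math. Soc. 95 (2017).
13. M. M. Fall, P. A. Feulefack, R. Y. Temgoua, T. Weth, *Morse index versus radial symmetry for fractional Dirichlet problems*, Adv. Math. 384 (2021).
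14. R. L. Frank, E. Lenzmann, *Uniqueness of non-linear ground states for fractional Laplacians in $\mathbb R$*, Acta Math. 210 (2013).
15. X. Ros-Oton, J. Serra, *The Dirichlet problem for the fractional Laplacian: regularity up to the boundary*, J. Math. Pures Appl. 101 (2014).
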